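\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\begin{document}
\title{Simple zeros of products of three Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show unconditionally that any product of three distinct Dirichlet
$L$-functions, and hence the Dedekind zeta function of any cyclic cubic
field, has infinitely many simple zeros in the critical strip.
\end{abstract}
\maketitle

\section{Introduction}
The non-trivial zeros of Dirichlet $L$-functions are expected to be simple,
and the $L$-functions of distinct primitive characters are expected to have
none in common. A product of distinct such functions should therefore have
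only simple zeros in the critical strip. For a single factor, Levinson's
method gives a positive proportion of simple zeros \cite{hb-simple}, and
the proportion is now known to exceed $\frac23$ \cite{af}. For two factors
one must also rule out common zeros. Conrey, Ghosh and Gonek \cite{cgg86}
did so in 1986, proving that the zeta function of a quadratic field has
infinitely many simple zeros; see \cite{bl} for recent work on unshared
zeros. The $L$-functions of holomorphic newforms, which also have degree
$2$, were treated in \cite{cg,booker}, with quantitative refinements in
\cite{defaveri,pc}. In degree $3$ or more we know of no published example,
apart from products with a repeated factor, for which the question reduces
to one of lower degree. In particular, we know of no published extension of
\cite{cgg86} to a cubic field. Here we settle the case of three Dirichlet
$L$-functions, with arbitrary vertical shifts.

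\begin{theorem}
\label{mainthm}
Let $\chi_1,\chi_2,\chi_3$ be primitive Dirichlet characters (possibly
trivial) and $t_1,t_2,t_3$ real numbers such that the pairs $(\chi_j,t_j)$
are distinct. Put $L_j(s)=L(s+it_j,\chi_j)$. Then, for every
$\varepsilon>0$ and all sufficiently large $T$, the function $L_1$ has at
least $T^{\frac1{12}-\varepsilon}$ simple zeros $\rho$ with
$$
0<\Re(\rho)<1,\qquad 0<\Im(\rho)\le T\qquad\text{and}\qquad
L_2(\rho)L_3(\rho)\ne0.
$$
In particular, the Dedekind zeta function of every cyclic cubic field has
infinitely many simple zeros in the critical strip.
\end{theorem}

It follows that a product of three shifted primitive Dirichlet
$L$-functions has infinitely many simple zeros in the strip unless all
three factors coincide. The proof gives the exponent
$\frac7{12}-\frac\Theta2$, where $\Theta$ is the supremum of the real parts
of the zeros of $L_1$. This is $\frac13$ under the Riemann hypothesis for
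$L_1$, and at least $\frac7{48}$ given the bound $\Theta\le\frac78$
announced in \cite{openai}, which we do not use.

Like \cite{cgg86}, we evaluate a sum over the zeros of $L_1$. Simple zeros
are detected as poles of $L_1\cdot(\log L_1)''$, a device taken from
\cite{booker}. We weight $L_1'L_2L_3(\rho)$ by one half of the approximate
functional equation of $L_1$. Since the two halves cancel at a zero, we may
use a different half on each side of the contour, and both sides then
become sums of additive twists with denominators up to $T^{1/2}$. Similar
sums, with denominators up to $T^{1/2-\varepsilon}$, are handled by the
large sieve in \cite{cgg98,bhb}. We need the endpoint, where that method
saves no power of $T$. However, the poles of $L_2$ and $L_3$ after twisting
produce a main term of size $T\log T$, and the large sieve can be made to
give $T(\log T)^{3/4+\varepsilon}$ by inserting a short Euler product and
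its inverse before applying Cauchy's inequality. The latter idea comes from
work on fractional moments \cite{rs,hrs}. A power of the logarithm is also
decisive at the edge of the large sieve in \cite{ry}.

The method has limits. It does not place the zeros on the critical line,
and it says nothing about cuspidal $L$-functions of degree $3$. Nor does it
reach non-normal cubic fields, since the large main term disappears when
$L_2L_3$ is replaced by the $L$-function of a cusp form.

\subsection*{Notation}
After translating $s=\sigma+it$, we may assume that $t_1=0$. Let $q_j$ be
the conductor of $\chi_j$, $q=q_1q_2q_3$ and
$\omega_j(n)=\chi_j(n)n^{-it_j}$. We write
$L(s,\omega)=\sum\omega(n)n^{-s}$, $e(x)=e^{2\pi ix}$ and
$\widetilde\Phi(s)=\int_0^\infty\Phi(x)x^{s-1}\,dx$. For $i\ne j$, the
series $\sum_p\omega_i\overline\omega_j(p)/p$ converges by the prime number
theorem in progressions. Hence the Euler product for
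$L(1,\omega_i\overline\omega_j)$ converges to that value, which is finite
and non-zero, and
\begin{equation}
\label{variance}
\sum_{p\le y}\frac{|\omega_1(p)+\omega_2(p)+\omega_3(p)|^2}p
=3\log\log y+O(1).
\end{equation}

Throughout, $T$ is large, $\ell=\log T$, and $A$ denotes an arbitrarily
large constant. A quantity is \emph{negligible} if it is $O_A(T^{-A})$.
Implied constants may depend on all fixed data. The letters $a,b,c$ denote
complex numbers of modulus at most $1/\ell$, and all estimates are uniform
in them. Put
$$
G_{a,b}(s)=L_2(s)L_3(s)\frac{L_1(s+a)L_1(s+b)}{L_1(s)}
=\sum_{n=1}^\infty f_{a,b}(n)n^{-s},
$$
so that $|f_{a,b}(n)|\le d_5(n)n^{1/\ell}$.

Write the functional equations as $\zeta(s)=X(s)\zeta(1-s)$ and
$L_j(s)=X_j(s)\overline{L_j(1-\bar s)}$. For bounded $\sigma$ and large
$t=2\pi Tx$, Stirling's formula gives, up to factors $1+O(1/t)$,
\begin{equation}
\label{stirling}
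\begin{gathered}
X(s)\sim(Tx)^{\frac12-s}e^{i(t+\frac\pi4)},\qquad
X_j(s)\sim\lambda_jq_j^{1-s}x^{-it_j}X(s),\\
X_1(s+c)\sim(q_1Tx)^{-c}X_1(s).
\end{gathered}
\end{equation}
Here $\lambda_j=\chi_j(-1)\tau(\chi_j)q_j^{-1}(q_jT)^{-it_j}$, with
$\tau$ the Gauss sum, so that $|\lambda_j|^2=1/q_j$.

Our main terms involve the following constants. For $\{i,j\}=\{2,3\}$,
$v\in\Z$ and $y\in\Q_{>0}$, let
$$
\kappa_{ij,p}(v)=\sum_{\substack{\mu,\nu\ge0\\\nu-\mu=v}}
\frac{(\omega_1*\omega_i)(p^\mu)\,\overline{(\omega_1*\omega_j)(p^\nu)}}
{p^\mu},\qquad
\kappa_{ij}(y)=\prod_p\Bigl(1-\frac1p\Bigr)\kappa_{ij,p}(v_p(y)).
$$
Ramanujan's identity reads
$$
\kappa_{ij,p}(0)=
\Bigl(1-\frac{|\omega_1|^2\omega_i\overline\omega_j(p)}{p^2}\Bigr)
\prod_{k\in\{1,i\}}\prod_{l\in\{1,j\}}
\Bigl(1-\frac{\omega_k\overline\omega_l(p)}p\Bigr)^{-1}.
$$
Thus the product over $p$ converges, and $\kappa_{ij}(1)\ne0$. Exchanging
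$\mu$ and $\nu$ shows that
\begin{equation}
\label{kappasym}
\overline{\kappa_{ij}(1/y)}=y^{-1}\kappa_{ji}(y).
\end{equation}

Finally, $\psi$ always denotes a primitive character and $r$ its conductor.
For a Dirichlet series $F(s)=\sum a_nn^{-s}$ we put
$F(s,\psi)=\sum a_n\psi(n)n^{-s}$ and $\|F\|^2=\sum|a_n|^2/n$. The large
sieve \cite[Theorem~7.13]{ik} says that if $F$ has length $N$ then
\begin{equation}
\label{sieve}
\sum_{\psi:\,r\le2R}|F(\tfrac12+it,\psi)|^2\ll(R^2+N)\|F\|^2.
\end{equation}

\section{Proof of Theorem~\ref{mainthm}}
Call a smooth function $\Phi$ on $(0,\infty)$ a \emph{weight} if
$(x\partial_x)^j\Phi(x)\ll_{j,A}(x+1/x)^{-A}$ for all $j$ and $A$. Call a
smooth function $W$ on $(0,\infty)^2$ \emph{admissible} if there is a weight
$W_0$ such that
$$
(u\partial_u)^i(x\partial_x)^j\bigl(W(u,x)-e^{-u}W_0(x)\bigr)
\ll_{i,j,A}\min(u,u^{-A})(x+1/x)^{-A}.
$$
These functions may vary with $T$, provided that the implied constants do
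not. The theorem rests on the following asymptotic formula, which is proved
in Section~\ref{propsection}.

\begin{proposition}
\label{mainprop}
Fix $\alpha\in\Q_{>0}$, let $W$ be admissible, and put
$$
\Sigma(a,b,c;\alpha,W)=\alpha\sum_{m=1}^\infty
\frac{\overline\chi_1(m)}{m^{1+c}}\sum_{n=1}^\infty f_{a,b}(n)\,
e\Bigl(-\frac{\alpha n}m\Bigr)
W\Bigl(\frac m{\sqrt T},\frac{\alpha n}{mT}\Bigr).
$$
Then $\Sigma(a,b,c;\alpha,W)=T\,C(\alpha,W_0)M(a,b,c)+O(T\ell^{4/5})$, where
\begin{align*}
C(\alpha,W_0)&=\lambda_2\kappa_{32}(q_2\alpha)\widetilde W_0(1-it_2)
+\lambda_3\kappa_{23}(q_3\alpha)\widetilde W_0(1-it_3),\\
M(a,b,c)&=\frac1{2\pi i}\oint_{|z|=10/\ell}
\frac{(z+c)\,T^{z/2}}{(z+a+c)(z+b+c)}\frac{dz}z\ll\ell.
\end{align*}
\end{proposition}

Let $w(x)=\exp(-A_0(x+1/x))$, with $A_0$ fixed and so large that
$\widetilde w(1-it_2)\ne0$. This is possible because $w$ concentrates at
$x=1$ as $A_0\to\infty$. We first choose $\alpha$. For a prime $p\nmid q$,
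replacing $\alpha=1/q_2$ by $\alpha=p/q_2$ multiplies the two terms of
$C(\alpha,w)$ by numbers $\beta_2,\beta_3$ that do not depend on $T$ and
satisfy $\beta_j=\overline\omega_1(p)+\overline\omega_j(p)+O(1/p)$.
Since $\sum_p|\omega_2(p)-\omega_3(p)|^2/p$ diverges, we can fix $p$ with
$\beta_2\ne\beta_3$. Then
$$
C(p/q_2,w)-\beta_3C(1/q_2,w)
=(\beta_2-\beta_3)\lambda_2\kappa_{32}(1)\widetilde w(1-it_2),
$$
whose modulus is a positive constant. So for each $T$ we may take
$\alpha\in\{1/q_2,p/q_2\}$ such that $C=C(\alpha,w)$ satisfies
$|C|\asymp1$.

Fix a small $\eta>0$; constants in exponents $O(\eta)$ are absolute. Choose
$T_1=T^{1-\eta}+O(1)$ and $T_2=T^{1+\eta}+O(1)$ at distance $\gg1/\ell$
from the ordinates of the zeros of $L_1$. Define
$$
K(s)=\frac{\alpha^{1-s}}{X_1(s)X(s)}\,w\Bigl(\frac s{2\pi iT}\Bigr),
\qquad
\langle F\rangle_\pm=\frac1{2\pi i}
\int_{\sigma_\pm+iT_1}^{\sigma_\pm+iT_2}F(s)K(s)\,ds,
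$$
where $\sigma_+=1+\eta$ and $\sigma_-=-\eta$. The function $K$ is
holomorphic on the rectangle bounded by these two segments, and negligible
on its horizontal sides. With
$V(y)=\frac1{2\pi i}\int_{\Re(z)=2}y^{-z}e^{z^2}\frac{dz}z$, let
\begin{equation}
\label{Bdef}
B(s)=\sum_{m=1}^\infty\frac{\chi_1(m)}{m^s}V\Bigl(\frac m{\sqrt T}\Bigr)
=\frac1{2\pi i}\int_{\Re(z)=2}L_1(s+z)T^{z/2}e^{z^2}\frac{dz}z,
\end{equation}
and put $B^*=L_1-B$. The sum that we shall evaluate is
$$
S=\sum_{\substack{L_1(\rho)=0\\T_1<\Im(\rho)<T_2}}
L_1'(\rho)L_2(\rho)L_3(\rho)B(\rho)K(\rho).
$$
Only simple zeros of $L_1$ at which $L_2L_3\ne0$ contribute to it.

Write $[a^2]$ for the coefficient of $a^2$ in a Taylor series, and let
$$
G=[a^2]\,G_{a,-a}=L_1L_2L_3\cdot(\log L_1)''.
$$
Inside the rectangle, $G$ can have poles only at simple zeros $\rho$ of
$L_1$, and its residue there is $-L_1'L_2L_3(\rho)$. Up to negligible
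errors, the residue theorem gives
$$
S=\langle GB\rangle_--\langle GB\rangle_+
=\langle GB^*\rangle_++\langle GB\rangle_--\langle GL_1\rangle_+.
$$
Now set
$$
I(a,b,c)=\langle G_{a,b}(s)B^*(s+c)\rangle_+
+\langle G_{a,b}(s)B(s+c)\rangle_-.
$$
We have $G_{a,-a}(s)L_1(s)=G_{a,0}(s)L_1(s-a)$, and $G_{a,0}$ has no poles
in the rectangle. Splitting $L_1(s-a)$ as $B^*+B$ and moving the second
part to the left, we find that
$\langle G_{a,-a}L_1\rangle_+$ differs negligibly from $I(a,0,-a)$. Hence
\begin{equation}
\label{SI}
S=[a^2]\bigl(I(a,-a,0)-I(a,0,-a)\bigr)+O(1).
\end{equation}

\begin{lemma}
\label{Ilemma}
We have
$$
I(a,b,c)=CT\bigl(T^{-c}M(a,b,-c)+T^{-a-b}M(-a,-b,c)\bigr)+O(T\ell^{4/5}).
$$
\end{lemma}
\begin{proof}
Write $t=2\pi Tx$. Let $\Psi$ stand for any function on $[T_1,T_2]$ such
that $\Psi(t)$ and $t\Psi'(t)$ are $O(T^{-1+O(\eta)})$. The relative errors
in \eqref{stirling} are of this type, as is that in replacing
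$w(s/2\pi iT)$ by $w(x)$. If $\Phi$ is a weight and $\sigma=\sigma_+$,
then uniformly for $y>0$,
\begin{equation}
\label{stationary}
\frac1{2\pi}\int_{T_1}^{T_2}\frac{y^{-s}}{X(s)}
\bigl(\Phi(x)+\Psi(t)\bigr)\,dt
=e(-y)\Phi\Bigl(\frac yT\Bigr)
+O\Bigl(T^{-1+O(\eta)}\Bigl(\frac Ty\Bigr)^\sigma\Bigr).
\end{equation}
Indeed, by \eqref{stirling} the left side has the form
$$
e^{-\frac{\pi i}4}\sqrt T\,\Bigl(\frac Ty\Bigr)^\sigma
\int x^{\sigma-\frac12}\,e\Bigl(Tx\log\frac{Tx}y-Tx\Bigr)
\bigl(\Phi(x)+\Psi(t)\bigr)\,dx.
$$
The phase is stationary at $x=y/T$, and its second derivative $T/x$ does
not depend on $y$. We obtain \eqref{stationary} by applying stationary
phase to $\Phi$ and the second derivative test to $\Psi$.

Next, move the contour in \eqref{Bdef} to the left and use the functional
equation. Up to a negligible error, this gives
$$
B^*(s)=X_1(s)\sum_{m=1}^\infty\frac{\overline\chi_1(m)}{m^{1-s}}V_s(m),
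\qquad
V_s(m)=\frac1{2\pi i}\int_{\Re(z)=2}\frac{X_1(s-z)}{X_1(s)}
\frac{e^{z^2}}{(m\sqrt T)^z}\frac{dz}z.
$$
By Stirling's formula, $V_{s+c}(m)=V(m/(q_1x\sqrt T))+\Psi(t)$ uniformly
in $m$, and the terms with $m>T^{\frac12+2\eta}$ are negligible. Expand
$G_{a,b}$ into its Dirichlet series and apply \eqref{stationary} with
$y=\alpha n/m$. The errors add up to
$$
\ll T^{-1+O(\eta)}\sum_{m\le T^{1/2+2\eta}}\frac1m
\sum_{n=1}^\infty|f_{a,b}(n)|\Bigl(\frac{mT}n\Bigr)^{1+\eta}
\ll T^{\frac12+O(\eta)}.
$$
Therefore
\begin{equation}
\label{right}
\langle G_{a,b}(s)B^*(s+c)\rangle_+=T^{-c}\,\Sigma(a,b,-c;\alpha,W)+O(T),
\end{equation}
with the admissible function $W(u,x)=(q_1x)^{-c}w(x)V(u/(q_1x))$.

On the left segment put $s'=1-\bar s$ and $\alpha'=1/(q_2q_3\alpha)$. By
the functional equations and \eqref{stirling}, up to a factor $1+\Psi(t)$,
$$
G_{a,b}(s)K(s)\sim\frac{\lambda_2\lambda_3}{\alpha'}\,
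\frac{w(x)}{(q_1Tx)^{a+b}x^{i(t_2+t_3)}}\;
\overline{G_{-\bar a,-\bar b}(s')\,(\alpha')^{1-s'}X(s')^{-1}}.
$$
The same argument, applied to the complex conjugate, now gives
\begin{equation}
\label{left}
\langle G_{a,b}(s)B(s+c)\rangle_-
=T^{-a-b}\frac{\lambda_2\lambda_3}{\alpha'}\,
\overline{\Sigma(-\bar a,-\bar b,\bar c;\alpha',W')}+O(T),
\end{equation}
where $W'(u,x)=(q_1x)^{-\bar a-\bar b}x^{i(t_2+t_3)}w(x)V(u)$.

Apply Proposition~\ref{mainprop} to \eqref{right} and \eqref{left}.
Dropping the factors $(q_1x)^{-c}$ and $(q_1x)^{-\bar a-\bar b}$ changes
the main terms by $O(T)$. It remains to observe that, by \eqref{kappasym}
and $|\lambda_j|^2=1/q_j$,
$$
\frac{\lambda_2\lambda_3}{\alpha'}\,
\overline{C(\alpha',x^{i(t_2+t_3)}w)}
=\lambda_3\kappa_{23}(q_3\alpha)\widetilde w(1-it_3)
+\lambda_2\kappa_{32}(q_2\alpha)\widetilde w(1-it_2)=C.
$$
\end{proof}

Computing residues, we have
$$
M(a,-a,0)=\frac{\sinh(a\ell/2)}a\qquad\text{and}\qquad
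M(a,0,a)=\frac{1-T^{-a}}{2a}.
$$
Lemma~\ref{Ilemma} thus yields
$$
I(a,-a,0)-I(a,0,-a)
=CT\,\frac{2\sinh(a\ell/2)-\sinh(a\ell)}a+O(T\ell^{4/5}).
$$
The left side is holomorphic in $a$. By \eqref{SI} and Cauchy's formula on
the circle $|a|=1/\ell$,
\begin{equation}
\label{Sasymp}
S=-\tfrac18CT\ell^3+O(T\ell^{14/5}).
\end{equation}

It remains to bound a single term of $S$. Let $\beta=\Re(\rho)$. We use
Weyl's bound $L_j(\frac12+it)\ll(1+|t|)^{\frac16+\varepsilon}$, and omit
factors $T^{O(\eta)}$. By convexity and the functional equation, each of
$L_1'(\rho)$, $L_2(\rho)$, $L_3(\rho)$ is $\ll T^{(1-\beta)/3}$ if
$\beta\ge\frac12$, and $\ll T^{\frac12-\frac{2\beta}3}$ if
$\beta\le\frac12$. When $s=\rho$, the integrand in \eqref{Bdef} is regular
at $z=0$. We may therefore move the contour to $\Re(z)=\frac12-\beta$,
whatever the sign of that number, and obtain
$B(\rho)\ll T^{\frac16+\frac14-\frac\beta2}$. (A pole of $L_1$ contributes
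negligibly.) Since $K(\rho)\ll T^{2\beta-1}$, every term of $S$ is
$$
\ll T^{\frac5{12}+\frac12\max(\beta,1-\beta)+O(\eta)}
\le T^{\frac5{12}+\frac\Theta2+O(\eta)}.
$$
By \eqref{Sasymp}, at least $T^{\frac7{12}-\frac\Theta2-O(\eta)}$ of the
terms are non-zero. Since $\Theta\le1$ and $\eta$ is arbitrarily small,
Theorem~\ref{mainthm} follows. For its last assertion, recall that the zeta
function of a cyclic cubic field is $\zeta(s)L(s,\chi)L(s,\overline\chi)$
for a primitive cubic character $\chi$.

\section{Proof of Proposition~\ref{mainprop}}
\label{propsection}
In this section we write $f=f_{a,b}$ and $G=G_{a,b}$. We begin by passing
to multiplicative characters. For $y\in\Q_{>0}$ let
$g_\psi(y)=\prod_pg_\psi(p^{v_p(y)})$, where
$$
g_\psi(p^v)=
\begin{cases}
\psi(p^v)&\text{if }v\ge0,\\
-\overline\psi(p)/(p-1)&\text{if }v=-1,\\
0&\text{if }v\le-2.
\end{cases}
$$
The character modulo $k$ induced by $\psi$ has Gauss sum
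$\mu(k/r)\psi(k/r)\tau(\psi)$. Expanding $e(-y)$ in characters modulo the
denominator $k$ of $y$, we therefore get
$$
e(-y)=\sum_\psi\frac{\overline{\tau(\psi)}}{\varphi(r)}\,g_\psi(ry),
$$
where the terms with $r\nmid k$ vanish. Thus
\begin{equation}
\label{decomp}
\Sigma(a,b,c;\alpha,W)=\alpha\sum_\psi
\frac{\overline{\tau(\psi)}}{\varphi(r)}
\sum_{m=1}^\infty\frac{\overline\chi_1(m)}{m^{1+c}}S_\psi(m),
\end{equation}
where
$$
S_\psi(m)=\sum_{n=1}^\infty f(n)\,g_\psi\Bigl(\frac{r\alpha n}m\Bigr)
W\Bigl(\frac m{\sqrt T},\frac{\alpha n}{mT}\Bigr).
$$
The terms with $m>T^{0.51}$ are negligible, and we discard them. Write
$\alpha=\alpha_1/\alpha_2$ in lowest terms. Then $S_\psi(m)=0$ unless
$h=\alpha_2m/r$ is an integer. Note that $m\asymp rh$,
$r\alpha/m=\alpha_1/h$ and
$|\tau(\psi)|/\varphi(r)\ll r^{-1/2}\log\ell$.

By multiplicativity,
$\sum_nf(n)g_\psi(ny)n^{-s}=G(s,\psi)E_\psi(s,y)$, where $E_\psi(s,y)$ is a
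finite product of local factors. The factor at $p$ is $\psi(p^v)$ if
$v_p(y)=v\ge0$. If $v_p(y)=-v<0$, it is
\begin{equation}
\label{Elocal}
G_p(s,\psi)^{-1}\Bigl(-\frac{\overline\psi(p)f(p^{v-1})}{(p-1)p^{(v-1)s}}
+\sum_{\mu\ge v}\frac{f(p^\mu)\psi(p^{\mu-v})}{p^{\mu s}}\Bigr),
\end{equation}
where $G_p$ is the Euler factor of $G$. The coefficients of $G$ and $1/G$
are at most $d_5(n)n^{1/\ell}$ in modulus. It follows that the Dirichlet
coefficients of $E_\psi(s,\alpha_1/h)$ are bounded by numbers $E_h(k)$,
independent of $\psi$, such that
\begin{equation}
\label{Ebound}
\sum_{k=1}^\infty E_h(k)k^{-\sigma}\ll d(h)^{O(1)}h^{-\sigma}
\qquad(\tfrac12\le\sigma\le1+3/\ell,\ h\le T).
\end{equation}
Let $\widetilde W(u,s)$ be the Mellin transform of $W$ in its second
variable. It is $\ll(1+u)^{-A}(1+|s|)^{-A}$ in vertical strips, and
\begin{equation}
\label{Smellin}
S_\psi(m)=\frac1{2\pi i}\int_{\sigma=1+3/\ell}G(s,\psi)
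E_\psi\Bigl(s,\frac{r\alpha}m\Bigr)\Bigl(\frac{mT}\alpha\Bigr)^s
\widetilde W\Bigl(\frac m{\sqrt T},s\Bigr)\,ds.
\end{equation}
By \eqref{Ebound}, the product of the two middle factors is
$\ll d(h)^{O(1)}(rT)^\sigma$. We treat three ranges of $r$ in turn.

\begin{lemma}
\label{smalllemma}
For any fixed $D>0$, the terms of \eqref{decomp} with $r\le\ell^D$
contribute $T\,C(\alpha,W_0)M(a,b,c)+O(T)$.
\end{lemma}
\begin{proof}
In \eqref{Smellin}, move the part $|t|\le e^{\sqrt\ell}$ of the contour to
$\sigma=1-c_0/\sqrt\ell$, for a small constant $c_0>0$. By the classical
zero-free region and Siegel's theorem \cite[Ch.~11]{mv}, we meet no zero of
$L(s,\chi_1\psi)$, and $G(s,\psi)\ll\ell^{O(1)}$ on the new contour. The
shifted integrals contribute $O(T\ell^{O(1)}e^{-c_0\sqrt\ell})$ to
\eqref{decomp}. The only poles crossed are those at $s=1-a$ and $s=1-b$
when $\psi=\overline\chi_1$, and a simple pole at $s_j=1-it_j$ when
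$\psi=\overline\chi_j$ with $j=2,3$. If some of the $\chi_j$ coincide, the
corresponding points $1-it_j$ are distinct, so the three cases can still be
treated separately. In the residues we restore the terms with $m>T^{0.51}$,
at negligible cost.

Let $\psi=\overline\chi_j$ with $j\in\{1,2,3\}$. The sum over $m$ that
occurs in the residues is
\begin{multline}
\label{msum}
\sum_{m=1}^\infty\overline\chi_1(m)m^{s-1-c}
E_\psi\Bigl(s,\frac{q_j\alpha}m\Bigr)
\widetilde W\Bigl(\frac m{\sqrt T},s\Bigr)\\
=\frac1{2\pi i}\int_{\Re(z)=1}Y(s,z+c)\widehat W(z,s)T^{z/2}\,dz,
\end{multline}
where $Y(s,z)=\sum_m\overline\chi_1(m)m^{s-1-z}E_\psi(s,q_j\alpha/m)$, and
$\widehat W$ is the Mellin transform of $W$ in both variables. For
$\Re(z)>-1$ the function $\widehat W$ decays rapidly on vertical lines, and
its only singularity is a simple pole at $z=0$ with residue
$\widetilde W_0(s)$.

The series $Y$ has an Euler product. Suppose that $\Re(z)\ge-\frac1{20}$
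and $|\sigma-1|\le\frac1{20}$. By \eqref{Elocal}, the factor at a prime
$p\nmid q\alpha_1\alpha_2$ is
$$
1+\overline\chi_1(p)\bigl(f(p)-\chi_j(p)p^{s-1}\bigr)p^{-1-z}+O(p^{-3/2}).
$$
Hence, in this region, $Y(s,z)$ is a bounded holomorphic function of
$(s,z,a,b)$ times
\begin{equation}
\label{Yfactor}
\frac{\zeta(1+z+a)\zeta(1+z+b)}{\zeta(1+z)}\cdot
\frac{L(1+z,\omega_2\overline\chi_1)L(1+z,\omega_3\overline\chi_1)}
{L(2+z-s,\chi_j\overline\chi_1)}.
\end{equation}
For $|s-(1-it_j)|\le2/\ell$, another use of the zero-free region lets us
replace the line in \eqref{msum} by the circle $|z|=10/\ell$, with an error
$O(\ell^{-A})$.

When $j=1$, we write the sum of the residues as an integral over
$|s-1|=2/\ell$. On the two circles we have $Y\ll1$, $\widehat W\ll\ell$,
$G(s,\psi)\ll\ell$ and $T^s\ll T$. These poles therefore contribute $O(T)$.

Now let $j=2$ and $s=s_2$. The last denominator in \eqref{Yfactor} cancels
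$L(1+z,\omega_2\overline\chi_1)$, so that
$$
Y(s_2,z)\mathop{\rm Res}_{s=s_2}G(s,\psi)=\frac z{(z+a)(z+b)}H(z,a,b),
$$
with $H$ holomorphic near the origin. The contribution of this pole is thus
\begin{equation}
\label{polecontribution}
\alpha\Bigl(\frac T\alpha\Bigr)^{s_2}
\frac{\chi_2(-1)\tau(\chi_2)}{\varphi(q_2)}
H(0,0,0)\widetilde W_0(s_2)M(a,b,c)+O(T).
\end{equation}
Comparing Euler products, we have $H(0,0,0)=\prod_p(1-1/p)^2Z_p$, where
$v=v_p(q_2\alpha)$ and
$$
Z_p=\sum_{\mu,\nu\ge0}f_{0,0}(p^\mu)\overline\chi_1(p^\nu)
g_\psi(p^{\mu+v-\nu})p^{-\mu s_2+\nu(s_2-1)}.
$$
Summing a geometric series shows that, for $u\in\Z$,
$$
\sum_{k\ge0}\frac{\chi_2(p^k)}{p^k}g_\psi(p^{k+u})=
\begin{cases}
(1-|\chi_2(p)|/p)^{-1}\,\overline\chi_2(p^u)&\text{if }u\ge0,\\
0&\text{if }u<0.
\end{cases}
$$
Since $f_{0,0}=\omega_2*(\omega_1*\omega_3)$, this gives
$Z_p=(1-|\chi_2(p)|/p)^{-1}p^{-ivt_2}\kappa_{32,p}(v)$. Therefore
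$$
H(0,0,0)=\frac{\varphi(q_2)}{q_2}(q_2\alpha)^{-it_2}\kappa_{32}(q_2\alpha),
$$
and \eqref{polecontribution} equals
$T\lambda_2\kappa_{32}(q_2\alpha)\widetilde W_0(1-it_2)M(a,b,c)+O(T)$.
The case $j=3$ is symmetric.
\end{proof}

\begin{lemma}
\label{middlelemma}
If $D$ is sufficiently large, the terms of \eqref{decomp} with
$\ell^D<r\le T^{1/20}$ contribute $O(T)$.
\end{lemma}
\begin{proof}
We follow Gallagher \cite{gallagher}. Consider a range $R<r\le2R$. Put
$L=L(s,\chi_1\psi)$ and $P=\sum_{n\le R^2}\mu\chi_1\psi(n)n^{-s}$, and write
$$
G(s,\psi)=G(s,\psi)(1-LP)^2+G(s,\psi)L\cdot(2P-LP^2).
$$
In \eqref{Smellin} we leave the first term on the line $\sigma=1+3/\ell$,
where $G(s,\psi)\ll\ell^5$. The coefficients of $1-LP$ are bounded by
$d(n)$ and vanish for $n\le R^2$. Applying the large sieve to dyadic
blocks, we get $\sum_\psi|1-LP|^2\ll\ell^5$ on that line.

The second term is entire, because $r>q$, and we move it to
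$\sigma=\frac12$. There $P\ll R$, and each of the at most five
$L$-functions present is $\ll(R(1+|t|))^{1/2}$. The sum over $\psi$ is
therefore $\ll R^{13/2}(1+|t|)^{5/2}$. Altogether this range contributes
$$
\ll\ell^{O(1)}\sum_{h\le T}\frac{d(h)^{O(1)}}{R^{3/2}h}
\bigl(RT+(RT)^{1/2}R^{13/2}\bigr)
\ll\ell^{O(1)}\bigl(TR^{-1/2}+T^{1/2}R^{11/2}\bigr),
$$
with exponents independent of $D$. Now sum over dyadic $R$.
\end{proof}

For the remaining conductors the exact power of $\ell$ matters.

\begin{lemma}
\label{largelemma}
Let $T^{1/20}\le R\le T$ and $0<x\le T^2$, and for each $\psi$ let
$\Phi_\psi$ be a weight, with uniform implied constants. Then
$$
\sum_{\psi:\,R<r\le2R}\Bigl|\sum_{n=1}^\infty f(n)\psi(n)
\Phi_\psi\Bigl(\frac nx\Bigr)\Bigr|
\ll x^{1/2}R^2\ell^{\frac34+\varepsilon}
+T^{1/100}\bigl(x^{3/4}R^{9/8}+x\bigr).
$$
\end{lemma}
\begin{proof}
The case $x<1$ is trivial, so let $x\ge1$. Put $\delta=10^{-3}$. By a
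\emph{piece} we mean a Dirichlet polynomial
$$
P(s)=\sum_{n=1}^\infty\phi(n)\,U\Bigl(\frac{\log n}\ell\Bigr)n^{-s}.
$$
Here $\phi$ is one of $\omega_1,\omega_2,\omega_3,\mu\omega_1$, possibly
restricted to integers coprime to $q$, and $U$ is a smooth function on $\R$
whose support and derivatives are bounded independently of $T$. (Smoothing
on this logarithmic scale is also used in \cite{bcr}.)

\emph{Step 1: decomposition into pieces.}
We use Heath-Brown's identity \cite{hb-identity}. Let $P_0$ be a piece with
$\phi=\mu\omega_1$, where $U=1$ on $[0,\delta]$ and $U=0$ beyond $2\delta$.
With $J=3/\delta$, the coefficients of $(1-L_1P_0)^J$ vanish for
$n\le T^3$. For such $n$, it follows that $f(n)$ is the $n$th coefficient of
$$
\sum_{k=1}^J(-1)^{k-1}\binom Jk
L_2(s)L_3(s)L_1(s+a)L_1(s+b)L_1(s)^{k-1}P_0(s)^k.
$$
Each term has at most $2J+3$ factors. To each factor apply a smooth
partition of unity in $(\log n)/\ell$, with supports of length at most
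$\delta/(2J+3)$, and absorb $n^{-a}$ and $n^{-b}$ into $U$. Since the range
$n>xT^\delta$ is negligible, we are left with $O(1)$ products $\prod_iP_i$
of pieces. Their lengths $N_i\ge1$ and their functions $\phi_i$ satisfy
\begin{equation}
\label{pieces}
\prod_iN_i\le xT^{2\delta},\qquad
\sum_i\phi_i(p)=\omega_1(p)+\omega_2(p)+\omega_3(p)\quad(p\nmid q).
\end{equation}
By Mellin inversion, it suffices to show that for $s=\frac12+it$ with
$|t|\le T^\delta$,
\begin{equation}
\label{goal}
\sum_{\psi:\,R<r\le2R}\prod_i|P_i(s,\psi)|
\ll\ell^{\frac34+\varepsilon}
\bigl(R^2+T^{3\delta}(x^{1/4}R^{9/8}+x^{1/2})\bigr).
\end{equation}

\emph{Step 2: shortening the long pieces.}
Suppose that a piece $P$ has length exceeding $R^{1/2}T^{3\delta}$. Then
$\phi=\omega_j$ for some $j$. Since $L(s,\omega_j\psi)$ is entire, Fourier
inversion and a shift of contour give
$$
P(s,\psi)\ll\int_\R|L(s+i\xi/\ell,\omega_j\psi)|\frac{d\xi}{(1+|\xi|)^A},
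$$
and the range $|\xi|>T^\delta$ is negligible. Let $\psi^*$ be the primitive
character inducing $\chi_j\psi$. Its conductor is $r^*\asymp R$, and it
agrees with $\chi_j\psi$ on integers coprime to $q$. Put
$s'=s+it_j+i\xi/\ell$. As $\Re(s')=\frac12$, the approximate functional
equation \cite[Theorem~5.3]{ik} gives
$$
L(s+i\xi/\ell,\omega_j\psi)\ll\Bigl|\sum_{n=1}^\infty
\frac{\psi^*(n)}{n^{s'}}\int_{\Re(u)=1}\Bigl(\frac{\sqrt{r^*}}n\Bigr)^u
\frac{\gamma(s'+u)}{\gamma(s')}\mathcal H(u)\frac{du}u\Bigr|,
$$
where $\gamma$ is the gamma factor of $\psi^*$. We choose the test function
$$
\mathcal H(u)=e^{u^2}\int_\R H_0(v)e^{uv\ell}\,dv,
$$
with $H_0$ smooth, real, even, supported in $[-\delta,\delta]$ and of
integral $1$.

For bounded $\Re(u)\ge0$, the quotient of gamma factors is
$\ll(1+|s'|)^{\Re(u)/2}e^{\pi|u|/2}$. Moving the contour to the right shows
that the terms with $n>R^{1/2}T^{2\delta}$ are negligible. Write $n=n_0n'$
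with $n_0\mid q^\infty$ and $(n',q)=1$. We may then insert a smooth factor
$U((\log n')/\ell)$ which equals $1$ for $1\le n'\le R^{1/2}T^{2\delta}$
and vanishes for $n'>R^{1/2}T^{3\delta}$. Having done so, move the contour
to $\Re(u)=1/\ell$, where
$\mathcal H(u)\ll e^{-|u|^2}(1+\ell|u|)^{-A}$, and sum trivially over
$n_0$. This yields
$$
P(s,\psi)\ll T^{-A}+\int_\R|P'(s+i\xi/\ell,\psi)|\frac{d\xi}{(1+|\xi|)^A}.
$$
Here $P'$ is a piece of length $R^{1/2}T^{3\delta}$, independent of $\psi$,
whose function $\phi$ is $\omega_j$ restricted to integers coprime to $q$.

Replacing $P$ by $P'$ preserves \eqref{pieces}. The shift $i\xi/\ell$ can
be absorbed into $U$. This costs only a fixed power of $1+|\xi|$, because
the estimates below depend polynomially on the bounds for finitely many
derivatives of the functions $U$. In proving \eqref{goal} we may therefore
assume that every $N_i$ is at most $R^{1/2}T^{3\delta}$.

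Now distribute the pieces between two products $F_1$ and $F_2$, always
giving the next piece to the shorter product. The ratio of the two lengths
never exceeds $\max_iN_i$. So each length is at most
$x^{1/2}R^{1/4}T^{3\delta}$, and their product is at most $xT^{2\delta}$.

\emph{Step 3: balancing the small primes.}
For $k=1,2$, let $\nu_k(p)$ be the sum of the $\phi_i(p)$ over the pieces
in $F_k$. Put $y=\exp(\ell/(\log\ell)^2)$ and
$$
\Omega(s)=\exp\Bigl(\sum_{p\le y}\frac{\nu_2(p)-\nu_1(p)}{2p^s}\Bigr).
$$
The coefficients of $\Omega$ and $\Omega^{-1}$ are bounded by $d(n)^{O(1)}$
and supported on $y$-smooth integers. Let $\Omega_1$ and $\Omega_2$ be the
truncations of these two series to $n\le T^\delta$, and let
$\Delta=1-\Omega_1\Omega_2$. Then $\Delta$ is supported on $y$-smooth
integers in $(T^\delta,T^{2\delta}]$, and
\begin{equation}
\label{balance}
F_1F_2=(F_1\Omega_1)(F_2\Omega_2)+(F_1\Delta)F_2.
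\end{equation}

Let $Z$ be any Dirichlet series with coefficients $\ll d(n)^{O(1)}$
supported on $y$-smooth integers $n>T^\delta$. We claim that
\begin{equation}
\label{rankin}
\|F_kZ\|\ll\ell^{-A}.
\end{equation}
Indeed, $F_k$ has length $T^{O(1)}$, so by Rankin's trick the $n$th
coefficient of $F_kZ$ is
$$
\ll T^{-\delta/\log y}
\sum_{\substack{n_1n_2=n\\n_2\text{ is $y$-smooth}}}
\bigl(d(n_1)d(n_2)\bigr)^{O(1)}n_1^{-1/\ell}n_2^{1/\log y}.
$$
The sum is a multiplicative function of $n$. It is $O(p^{-1/\ell})$ at
primes and $O(p^{\mu/10})$ at prime powers $p^\mu$, so its norm is
$\ell^{O(1)}$. Since $T^{-\delta/\log y}=\exp(-\delta(\log\ell)^2)$, this
proves \eqref{rankin}.

Next we bound $\|F_1\Omega\|$. For each piece write
$U_i(v)=\int_\R u_i(\xi_i)e^{-(1+i\xi_i)v}\,d\xi_i$, with $u_i$ rapidly
decreasing. This expresses $F_1\Omega$ as an integral, against
$\prod_iu_i(\xi_i)$, of Dirichlet series whose coefficients $\theta(n)$ are
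multiplicative and bounded by $d(n)^{O(1)}$. Put $\Xi=2+\sum_i|\xi_i|$. By
\eqref{pieces}, for $p\le y$ with $p\nmid q$ we have
$$
\theta(p)=\tfrac12\bigl(\omega_1(p)+\omega_2(p)+\omega_3(p)\bigr)
+O\Bigl(\min\Bigl(1,\frac{\Xi\log p}\ell\Bigr)\Bigr),
$$
while $\theta(p)\ll p^{-1/\ell}$ for $p>y$. Hence \eqref{variance} gives
$$
\sum_{n=1}^\infty\frac{|\theta(n)|^2}n
\ll\exp\Bigl(\sum_p\frac{|\theta(p)|^2}p\Bigr)
\ll\ell^{3/4}(\Xi\log\ell)^{O(1)}.
$$
By Minkowski's inequality, $\|F_1\Omega\|\ll\ell^{\frac38+\varepsilon}$,
and the same bound holds for $\|F_2\Omega^{-1}\|$. Apply \eqref{rankin}
with $Z=\Omega-\Omega_1$, $\Omega^{-1}-\Omega_2$ and $\Delta$. Together
with the trivial bound $\|F_2\|\ll\ell^{O(1)}$, this gives
$$
\|F_1\Omega_1\|\,\|F_2\Omega_2\|+\|F_1\Delta\|\,\|F_2\|
\ll\ell^{\frac34+\varepsilon}.
$$

In each of the two products on the right of \eqref{balance}, the factors
have length at most $x^{1/2}R^{1/4}T^{5\delta}$, and the product of their
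lengths is at most $xT^{4\delta}$. Twisting by $\psi$ and applying Cauchy's
inequality and \eqref{sieve}, we obtain \eqref{goal}.
\end{proof}

It remains to estimate the terms of \eqref{decomp} with $R<r\le2R$, where
$T^{1/20}\le R\ll T^{0.51}$. Fix $h$, so that $m=rh/\alpha_2$. Expanding
$E_\psi$ into its Dirichlet series, we get
$$
|S_\psi(m)|\le\sum_{k=1}^\infty E_h(k)
\Bigl|\sum_{n=1}^\infty f(n)\psi(n)
W\Bigl(\frac m{\sqrt T},\frac{\alpha_1kn}{rhT}\Bigr)\Bigr|.
$$
The inner sum is $(1+Rh/\sqrt T)^{-A}$ times a sum of the kind in
Lemma~\ref{largelemma}, with $x=RhT/k$. We apply that lemma and sum over
$k$, using \eqref{Ebound} with $\sigma=\frac12,\frac34,1$. Since
$|\tau(\psi)|/(\varphi(r)m)\ll R^{-3/2}h^{-1}\log\ell$, the range
$R<r\le2R$ contributes
$$
\ll\Bigl(T^{1/2}R\,\ell^{\frac34+\varepsilon}
+T^{1/100}\ell\bigl(T^{3/4}R^{3/8}+TR^{-1/2}\bigr)\Bigr)
\sum_{h\le T}\frac{d(h)^{O(1)}}h\Bigl(1+\frac{Rh}{\sqrt T}\Bigr)^{-A}.
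$$
The sum over $h$ is $\ll\ell^{O(1)}$, so the terms containing $T^{1/100}$
contribute $O(T^{0.99})$ in total. The same sum is also
$\ll\min\bigl((\sqrt T/R)^{1/2},(\sqrt T/R)^2\bigr)$, so the first term,
summed over dyadic $R$, contributes $O(T\ell^{\frac34+\varepsilon})$.
With Lemmas~\ref{smalllemma} and \ref{middlelemma}, this proves the
proposition.
\qed

\begin{thebibliography}{99}
\bibitem{af}
L.~Alp\"oge and R.~Furman, \emph{More than two thirds of the zeros of the
Riemann zeta function are simple and on the critical line},
arXiv:2608.13637.

\bibitem{bl}
W.~Banks and K.~Loftus, \emph{Unshared zeros of Dirichlet $L$-functions},
arXiv:2607.22930.

\bibitem{bcr}
S.~Bettin, V.~Chandee and M.~Radziwi\l\l, \emph{The mean square of the
product of the Riemann zeta-function with Dirichlet polynomials},
J. Reine Angew. Math. \textbf{729} (2017), 51--79.

\bibitem{booker}
A.~R. Booker, \emph{Simple zeros of degree $2$ $L$-functions},
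J. Eur. Math. Soc. \textbf{18} (2016), 813--823.

\bibitem{bhb}
H.~M. Bui and D.~R. Heath-Brown, \emph{On simple zeros of the Riemann
zeta-function}, Bull. Lond. Math. Soc. \textbf{45} (2013), 953--961.

\bibitem{cg}
J.~B. Conrey and A.~Ghosh, \emph{Simple zeros of the Ramanujan
$\tau$-Dirichlet series}, Invent. Math. \textbf{94} (1988), 403--419.

\bibitem{cgg86}
J.~B. Conrey, A.~Ghosh and S.~M. Gonek, \emph{Simple zeros of the zeta
function of a quadratic number field.~I}, Invent. Math. \textbf{86} (1986),
563--576.

\bibitem{cgg98}
J.~B. Conrey, A.~Ghosh and S.~M. Gonek, \emph{Simple zeros of the Riemann
zeta-function}, Proc. London Math. Soc. (3) \textbf{76} (1998), 497--522.

\bibitem{defaveri}
A.~de~Faveri, \emph{Simple zeros of $\mathrm{GL}(2)$ $L$-functions},
J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem{gallagher}
P.~X. Gallagher, \emph{Bombieri's mean value theorem}, Mathematika
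\textbf{15} (1968), 1--6.

\bibitem{hrs}
W.~Heap, M.~Radziwi\l\l\ and K.~Soundararajan, \emph{Sharp upper bounds for
fractional moments of the Riemann zeta function}, Q. J. Math. \textbf{70}
(2019), 1387--1396.

\bibitem{hb-simple}
D.~R. Heath-Brown, \emph{Simple zeros of the Riemann zeta-function on the
critical line}, Bull. London Math. Soc. \textbf{11} (1979), 17--18.

\bibitem{hb-identity}
D.~R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized
Vaughan identity}, Canad. J. Math. \textbf{34} (1982), 1365--1377.

\bibitem{ik}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc.
Colloq. Publ., vol.~53, 2004.

\bibitem{mv}
H.~L. Montgomery and R.~C. Vaughan, \emph{Multiplicative number theory I:
Classical theory}, Cambridge University Press, 2007.

\bibitem{openai}
OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane
$\Re s>7/8$}, preprint, 2026, \texttt{github.com/openai/math}.

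\bibitem{pc}
A.~Pearce-Crump, \emph{The sixth moment of a degree two $L$-function of
arbitrary level}, arXiv:2609.39706.

\bibitem{rs}
M.~Radziwi\l\l\ and K.~Soundararajan, \emph{Moments and distribution of
central $L$-values of quadratic twists of elliptic curves}, Invent. Math.
\textbf{202} (2015), 1029--1068.

\bibitem{ry}
M.~Radziwi\l\l\ and L.~Yang, \emph{Non-vanishing of twists of
$\mathrm{GL}_4(\mathbb{A}_\Q)$ $L$-functions}, arXiv:2304.09171.
\end{thebibliography}
\end{document}
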